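\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\Leb}{\mathcal{L}}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\norm}[1]{\left\Vert#1\right\Vert}
\DeclareMathOperator*{\avg}{avg}

\begin{document}

\title[$BV$ determines the dimension]{The Banach space $BV(\R^n)$ determines the dimension\\ and related isomorphism problems}
\author{Claude}
\date{Autonomous unpublished manuscript}

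\begin{abstract}
We prove that $BV(\R^n)$ and $BV(\R^m)$ are isomorphic Banach spaces only if $n=m$, and that the same is true of $W^{1,1}$. More generally, in two or more variables, the isomorphism class of $W^{k,1}(\Omega)$ or $BV^k(\Omega)$ determines both the order $k$ and the number of variables, for every open set $\Omega$. It follows that the spaces $CH_0(\R^n)$ of divergences of continuous fields vanishing at infinity are pairwise non-isomorphic, and that the duals $\dot W^{1,1}(\R^n)^*$ are pairwise non-isometric. We also show that $C^k([0,1]^n)$ determines $n$ when $k\geq1$ is fixed, and determines $k$ when $n\geq 2$ is fixed. Finally, the Lipschitz-free spaces over Euclidean spaces of different dimensions are shown to be non-isomorphic.
\end{abstract}
\maketitle

\section{Introduction}

A basic question about the space $BV$ of functions of bounded variation, and about its dual, is how much of the geometry of $\R^n$ is recorded in the Banach space. Meyers and Ziemer \cite{MZ} found that a positive measure acts continuously on $BV(\R^n)$ exactly when it gives mass $O(r^{n-1})$ to balls of radius $r$. Phuc and Torres \cite{PT} treated signed measures, and identified those in the dual with the measures of the form $\dv F$, where $F$ is a bounded field. They also constructed isometric isomorphisms between several duals attached to the same $\R^n$. De Pauw and Torres \cite{DPT} studied the closed subspace $CH_0$ of the dual that corresponds to continuous fields vanishing at infinity.

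All these descriptions involve $n$, but isomorphisms need not respect the number of variables. For $1<p<\infty$ all the spaces $W^{k,p}(\R^n)$ are isomorphic to $L^p(0,1)$. The dimension is also lost in $L^1(\R^n)$, in the space of finite measures and, by Milutin's theorem, in $C([0,1]^n)$.

For smooth functions at the endpoints $p=1$ and $p=\infty$, the classical results separate one variable from several. The question goes back to Banach's book. It was answered for $C^k$ by Grothendieck and by Henkin \cite{H}, and for $W^{k,1}$ by Kislyakov \cite{Ki}. Pe{\l}czy\'nski and Wojciechowski \cite{PW1} proved that $W^{k,1}$ and $BV$ in several variables have no local unconditional structure. Naor and Schechtman \cite{NS} proved that the Lipschitz-free space $\mathcal F(\R^2)$ does not embed in $L^1$. These properties do not distinguish two variables from three, and we know of no earlier result that does so for any of these spaces. We refer to the survey \cite{PW2} for the isomorphic theory of Sobolev spaces, and to \cite{CCD} for the dimension problem for spaces of Lipschitz functions.

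In this paper we solve the dimension problem for all these spaces. Let $\Omega\subset\R^n$ and $\Omega'\subset\R^m$ be arbitrary nonempty open sets, and let $k,l\geq1$. We show that if $W^{k,1}(\Omega)$ or $BV^k(\Omega)$ is isomorphic to a complemented subspace of $W^{l,1}(\Omega')$ or $BV^l(\Omega')$, then
\begin{equation}\label{two}
n\leq m\qquad\text{and}\qquad \binom{n+k-1}{k}\leq\binom{m+l-1}{l}
\end{equation}
(see Theorem \ref{main}). In particular, for $n,m\geq2$,
\[
BV^k(\R^n)\simeq BV^l(\R^m)\iff W^{k,1}(\R^n)\simeq W^{l,1}(\R^m)\iff (k,n)=(l,m).
\]
For the dual of $BV$, this implies that the spaces $CH_0(\R^n)$ are pairwise non-isomorphic, and that the spaces $\dot W^{1,1}(\R^n)^*$ of divergences of bounded fields are pairwise non-isometric (see Theorem \ref{duals}). The second inequality in \eqref{two} also holds for the spaces $C^k([0,1]^n)$ (see Theorem \ref{Ck}). Moreover, $\mathcal F(\R^n)$ is isomorphic to a complemented subspace of $\mathcal F(\R^m)$ only if $n\leq m$ (see Theorem \ref{free}).

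The proof attaches finite dimensional linear maps to an arbitrary bounded operator $U$. At high frequencies, and in an averaged sense, $U$ satisfies
\[
D^lUu(y)\approx\sum_x A(x,y)\,D^ku(x),
\]
where the sum is countable and each $A(x,y)$ maps symmetric $k$-tensors to symmetric $l$-tensors. We call these maps the atoms of $U$. If $U$ has a left inverse, then cutoff functions in $x$ and $y$ isolate the contribution of each atom to the identity, and Ornstein's non-inequality forces each contribution to be a scalar. Hence some atom is injective. The atoms also preserve the cones of rank one tensors, and \eqref{two} follows.

Several ingredients come from earlier work. The representation of operators on $L^1$ by random measures, and the role of their atoms, are due to Kalton \cite{Ka}. Here the representation is available only along one direction of frequencies at a time. Averaging an operator over translations is a classical device in this subject, and the use of Wiener's lemma at infinity goes back at least to de Leeuw and Mirkil \cite{dLM}. Bourgain \cite{B2} exploited the compactness of commutators with cutoff functions in $C^k$. Our passage to martingales is a variant of his transference by lacunary frequencies \cite{B1}. Lemma \ref{ornstein} is a form of Ornstein's theorem \cite{O}, proved by the convexity argument of Kirchheim and Kristensen \cite{KK}; see also \cite{KSW} for the martingale point of view, and \cite{BP} for the application of Ornstein's theorem to multipliers.

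\section{Functions of bounded variation of order $k$}

We use complex scalars. Real operators can be complexified, so our results hold for real scalars as well.

Let $V_{k,n}$ be the Hilbert space of complex symmetric $k$-tensors over $\R^n$. Its dimension is $\binom{n+k-1}{k}$. We write $\theta^k=\theta\otimes\dots\otimes\theta$ and
\[
\Lambda_{k,n}=\{w\,\theta^k: w\in\C,\ \theta\in\R^n\}.
\]
This is a closed cone that spans $V_{k,n}$. The set of primitive vectors of $\Z^n$ is denoted by $\Theta$.

\begin{lemma}\label{eigen}
If every $\theta^k$, $\theta\in\Theta$, is an eigenvector of a linear map $L:V_{k,n}\to V_{k,n}$, then $L$ is a scalar.
\end{lemma}
\begin{proof}
By continuity $\theta^k$ is an eigenvector for every $\theta\in\R^n\setminus\{0\}$. The eigenvalue is a continuous function on the connected space $\R P^{n-1}$ and takes finitely many values, so it is constant.
\end{proof}

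For a nonempty open set $\Omega\subset\R^n$, let $BV^k(\Omega)$ consist of the functions $v\in W^{k-1,1}(\Omega)$ such that $D^kv$ is a finite measure. Thus $BV^1=BV$. For $n\geq2$, as in \cite{PT}, let $BV_{\frac n{n-1}}(\R^n)$ and $\dot W^{1,1}(\R^n)$ consist of the functions $v\in L^{\frac n{n-1}}(\R^n)$ such that $Dv$ is a finite measure or an integrable function, respectively.

\begin{definition}
A space of type $(k,n)$ is one of the Banach spaces $W^{k,1}(\Omega)$ and $BV^k(\Omega)$ or, if $k=1$, one of the spaces $\dot W^{1,1}(\R^n)$ and $BV_{\frac n{n-1}}(\R^n)$. Its norm is the total variation of the vector measure $\J v$, where $\J v=(v,Dv,\dots,D^kv)$ in the first two cases and $\J v=Dv$ in the last two.
\end{definition}

\begin{lemma}\label{cutoff}
Let $E$ be a space of type $(k,n)$ on $\Omega$ and let $\chi\in\C+C_c^\infty(\Omega)$. Then multiplication by $\chi$ is bounded on $E$, and $v\mapsto\J(\chi v)-\chi\J v$ is a compact operator from $E$ to $L^1$. If $\chi\in C_c^\infty(\Omega)$ and $j<k$, then $v\mapsto \chi D^jv$ is also compact.
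\end{lemma}
\begin{proof}
This follows from the Leibniz rule and Rellich's theorem, together with Sobolev's inequality for the two homogeneous spaces.
\end{proof}

Let $\T^n=\R^n/2\pi\Z^n$, with normalized measure. We write $e_\xi(x)=e^{i\xi\cdot x}$ and $\tau_zu=u(\cdot+z)$. We equip $W^{k,1}(\T^n)$ and $BV^k(\T^n)$ with the norm $|\hat u(0)|+\int|D^ku|$. By the Riemann--Lebesgue lemma $e_\xi/|\xi|^k\to0$ weakly in $W^{k,1}(\T^n)$ as $|\xi|\to\infty$. Hence
\begin{equation}\label{compact}
\norm{Re_\xi}=o(|\xi|^k)\quad\text{for every compact operator $R$ on $W^{k,1}(\T^n)$.}
\end{equation}

\begin{lemma}\label{torus}
If a space of type $(k,n)$ is isomorphic to a complemented subspace of a Banach space $E'$, then there are bounded operators $U:W^{k,1}(\T^n)\to E'$ and $P:E'\to BV^k(\T^n)$ such that $PUu=u$ for all $u$.
\end{lemma}
\begin{proof}
Choose a real $\psi\in C_c^\infty(\R^n)$ with $\sum_{z\in\Z^n}\psi(\cdot+2\pi z)^2=1$. After a translation and a dilation of $\Omega$, we may assume that $\psi$ is supported in $\Omega$. Compose the embedding with $u\mapsto\psi u$, and its left inverse with $v\mapsto\sum_z(\psi v)(\cdot+2\pi z)$.
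\end{proof}

We denote by $\avg_\eta$ the average over $\eta\in\Gamma_K=\{-K,\dots,K\}^n$, and we let $\Delta_K=\avg_\eta e_\eta$. Then $|\Delta_K|\leq1$, $\Delta_K(0)=1$, and $\Delta_K(x)\to0$ as $K\to\infty$ for $x\neq0$. Expanding the square gives Wiener's lemma in the following form. If $\beta$ is a nonatomic measure on $\T^n$ with values in a finite dimensional Hilbert space, then
\begin{equation}\label{wiener}
\sup_{\xi\in\Z^n}\ \avg_\eta\Big|\int e_{\eta+\xi}\,d\beta\Big|^2\leq\iint|\Delta_K(x-x')|\,d|\beta|(x)\,d|\beta|(x')\to0\quad\text{as }K\to\infty.
\end{equation}

\section{A martingale form of Ornstein's non-inequality}

\begin{definition}
A test is a finite sequence $F=(\theta_j,d_j)_{j=1}^J$, where $\theta_j\in\Theta$ and $d_j$ is a trigonometric polynomial of $(t_1,\dots,t_j)\in\T^j$ with mean zero in $t_j$. For a map $a$ from $\Theta$ to a normed space we let
\[
\norm{a}_F=\int_{\T^J}\Big|\sum_{j=1}^Jd_j(t)\,a(\theta_j)\Big|\,dt.
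\]
We write $\|\theta^k\|_F$ when $a(\theta)=\theta^k$.
\end{definition}

\begin{lemma}\label{ornstein}
Let $a$ and $b$ map $\Theta$ to finite dimensional complex normed spaces. If $\norm{b}_F\leq C\norm{a}_F$ for all tests $F$, then $b=L\circ a$ for a linear map $L$.
\end{lemma}
\begin{proof}
By density, the hypothesis holds for tests with merely integrable $d_j$, and we allow these in this proof. Let $h(\theta)=(a(\theta),b(\theta))$, let $\Lambda=\{w\,h(\theta):w\in\C,\ \theta\in\Theta\}$, and let $Z$ be the span of $\Lambda$. Put $g(v,w)=C|v|-|w|$ and
\[
G(z)=\inf_F\int_{\T^J}g\Big(z+\sum_jd_j(t)h(\theta_j)\Big)dt,\qquad z\in Z.
\]
By hypothesis $G(0)=0$. Hence $G$ is finite, Lipschitz and positively homogeneous, and $G\leq g$.

The function $G$ is convex along every real line with direction $h\in\Lambda$. Indeed, take a first step equal to $h$ on one half of $\T$ and to $-h$ on the other half. Continue, in new variables, with nearly optimal tests for $z+h$ and $z-h$, multiplied by the indicators of the two halves. This gives $2G(z)\leq G(z+h)+G(z-h)$.

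Fix $h\in\Lambda$. The function $s\mapsto G(z+sh)-sG(h)$ is convex, and it is bounded for $s\geq0$ because $G$ is Lipschitz and homogeneous. Thus it decreases to a limit $G'(z)\leq G(z)$ as $s\to\infty$. The function $G'$ is again Lipschitz, positively homogeneous and convex along $\Lambda$. It satisfies
\[
G'(z+sh)=G'(z)+sG(h)\quad\text{for all }z\in Z,\ s\in\R.
\]
If $G$ is affine with constant slope along some direction, then so is $G'$. Applying this operation successively with the elements of a real basis of $Z$ chosen from $\Lambda$, we obtain a real linear function $\ell\leq g$ on $Z$.

If $(0,w)\in Z$, then $0=\ell(0,w)+\ell(0,-w)\leq-2|w|$. So $Z$ is the graph of a linear map.
\end{proof}

\section{The atoms of an operator from $W^{k,1}(\T^n)$ to $L^1$}

In this section $\lambda$ is a $\sigma$-finite Borel measure on a torus or an open set $Y$, $W$ is a finite dimensional Hilbert space, and
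\[
T:W^{k,1}(\T^n)\to L^1(\lambda;W)
\]
is a bounded operator. By a \emph{kernel} we mean a Borel family $(\nu_y)_{y\in Y}$ of $W$-valued measures on $\T^n$ with $\int\norm{\nu_y}d\lambda<\infty$. We denote by $\avg_N$ the average over the integers $0<|N|\leq L$.

\begin{lemma}\label{kernel}
For each $\theta\in\Theta$ there is a kernel $\alpha^\theta$ such that, for every $\eta\in\Z^n$,
\begin{equation}\label{eps}
\varepsilon^\theta(\eta,N):=\int_Y\Big|\frac{Te_{\eta+N\theta}(y)}{(iN)^k}-\int e_{\eta+N\theta}\,d\alpha^\theta_y\Big|\,d\lambda(y)
\end{equation}
satisfies $\avg_N\varepsilon^\theta(\eta,N)\to0$ as $L\to\infty$.
\end{lemma}
\begin{proof}
We first recall that every bounded operator $S:L^1(\T^n)\to L^1(\lambda;W)$ has a kernel $\nu$ with
\begin{equation}\label{kalton}
Se_\xi(y)=\int e_\xi\,d\nu_y,\qquad\int\norm{\nu_y}d\lambda\leq\norm S.
\end{equation}
Indeed, let $\Phi_M$ be the Fej\'er kernel and $g_M(z,y)=S(\Phi_M(\cdot-z))(y)$. Then $\iint|g_M|\,dz\,d\lambda\leq\norm S$ and $\int e_\xi(z)g_M(z,y)\,dz=\hat\Phi_M(\xi)Se_\xi(y)$. By Fatou's lemma, for a.e.\ $y$ a subsequence of $g_M(\cdot,y)$ is bounded in $L^1$, and its weak* limit is the required measure.

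After a change of variables in $GL_n(\Z)$ we may assume that $\theta=(1,0,\dots,0)$. We write frequencies as $(N,\eta')$ with $\eta'\in\Z^{n-1}$. A fixed shift of $N$ changes $(iN)^{-k}$ by a factor tending to $1$, so it suffices to consider $\eta=(0,\eta')$.

Let $\varphi\in C_c^\infty(\R)$ be equal to $1$ near $0$, let $\Phi_M$ now be the Fej\'er kernel on $\T^{n-1}$, and let $Q_M$ be the Fourier multiplier with symbol
\[
\big(1-\varphi(N/M)\big)(iN)^{-k}\,\hat\Phi_M(\eta').
\]
For each integer $r\geq0$, the function $(1-\varphi(s))s^{-r}$ is the Fourier transform of a finite measure on $\R$; for $r\geq1$ this holds because it lies in $W^{1,2}(\R)$. So $(1-\varphi(N/M))N^{-r}$ is the Fourier transform of a measure on $\T$ of mass at most $CM^{-r}$. By Bernstein's inequality, the derivatives of order $r$ of $\Phi_M$ have $L^1$ norm at most $CM^r$. It follows that $Q_M:L^1(\T^n)\to W^{k,1}(\T^n)$ is bounded uniformly in $M$.

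Let $\nu^M$ be the kernel of $TQ_M$ given by \eqref{kalton}. Let $p:\T^n\to\T$ be the first coordinate, and let $\alpha_y^M$ be the restriction of $\nu_y^M$ to the union of the fibers of $p$ that have positive $|\nu^M_y|$-measure. This is a kernel, and $\int\|\alpha^M_y\|\,d\lambda\leq C$.

Fix $\eta'$ and let $M>|\eta'|$. The measure
\[
\beta_y^M=\hat\Phi_M(\eta')^{-1}\,p_\#\big(e_{(0,\eta')}\nu_y^M\big)
\]
satisfies $\int e^{iNs}d\beta^M_y(s)=(iN)^{-k}Te_{(N,\eta')}(y)$ for all large $|N|$. Two such measures, for different values of $M$, differ by a trigonometric polynomial. So their discrete part $\hat\Phi_M(\eta')^{-1}p_\#(e_{(0,\eta')}\alpha_y^M)$ does not depend on $M$. In other words,
\begin{equation}\label{coeff}
\hat\Phi_M(\eta')^{-1}\int e_{(N,\eta')}\,d\alpha_y^M
\end{equation}
is independent of $M>|\eta'|$, for every $N$.

Since $\hat\Phi_M(\eta')\to1$, Fatou's lemma gives a kernel $\alpha$ such that $\int e_{(N,\eta')}d\alpha_y$ equals \eqref{coeff} for all $N$ and $\eta'$. For large $|N|$, the integrand in \eqref{eps} is then the modulus of a Fourier coefficient of the nonatomic part of $\beta_y^M$. We conclude by \eqref{wiener} on $\T$ and dominated convergence.
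\end{proof}

\begin{definition}
The atoms of $T$ are the vectors $A^\theta(x,y)=\alpha^\theta_y(\{x\})$. We let $\mathcal A$ be the set of pairs $(x,y)$ at which some $A^\theta(x,y)$ is nonzero, and we define a measure $\omega$ on $\T^n\times Y$ by
\[
\int h\,d\omega=\int_Y\ \sum_{x:(x,y)\in\mathcal A}h(x,y)\,d\lambda(y).
\]
We write $A(x,y)$ for the map $\theta\mapsto A^\theta(x,y)$.
\end{definition}

Each $A^\theta$ is Borel and $\omega$-integrable. The set $\mathcal A$ has countable sections over $Y$. By the Lusin--Novikov theorem, it is covered by the graphs of countably many Borel maps $\sigma:Y\to\T^n$.

Multiply the expression in \eqref{eps} by $e_{-\eta-N\theta}(\sigma(y))$ and average, first in $N$ and then in $\eta$. This gives, for every Borel map $\sigma$,
\begin{equation}\label{inversion}
A^\theta(\sigma(y),y)=\lim_{K\to\infty}\avg_\eta\ \lim_{L\to\infty}\avg_N\ \frac{e_{-\eta-N\theta}(\sigma(y))\,Te_{\eta+N\theta}(y)}{(iN)^k}\quad\text{in }L^1(\lambda).
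\end{equation}
Note also that, if $f$ is a trigonometric polynomial and $\chi$ is a bounded Borel function, then $\chi(y)f\alpha_y^\theta$ satisfies \eqref{eps} for the operator $u\mapsto\chi T(fu)$. The atoms of this operator are therefore $f(x)\chi(y)A^\theta(x,y)$.

The next proposition compares different directions $\theta$.

\begin{proposition}\label{transfer}
Let a test $F$ and finitely many operators $T$ as above be given. There are random trigonometric polynomials $u_K$ such that, as $K\to\infty$:

{\bf (i)} $\E\,q(\tau_zu_K)=\E\,q(u_K)$ for every $z\in\T^n$ and every seminorm $q$.

{\bf (ii)} $\E\norm{u_K}_{W^{k,1}}\to\|\theta^k\|_F$.

{\bf (iii)} $\E\norm{Ru_K}\to0$ for every compact operator $R$ on $W^{k,1}(\T^n)$.

{\bf (iv)} For each of the given operators and every Borel map $\sigma$,
\[
\int_Y\norm{A(\sigma(y),y)}_Fd\lambda\leq\liminf\E\norm{Tu_K}\leq\limsup\E\norm{Tu_K}\leq\int\norm{A}_Fd\omega.
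\]
\end{proposition}
\begin{proof}
Write $d_j=\sum_pc_{j,p}e^{ip\cdot t}$, a finite sum over $p\in\Z^j$ with $p_j\neq0$. Given $K\geq2$, we choose integers $N_1,\dots,N_J\geq K$ successively. For each term $(j,p)$ and each $\eta\in\Gamma_K$, we require that $\eta^*=\eta+\sum_{s<j}p_sN_s\theta_s$ satisfy
\[
|\eta^*|\leq N_j/K\qquad\text{and}\qquad\varepsilon^{\theta_j}(\eta^*,p_jN_j)\leq1/K
\]
for all the given operators. This is possible because, by Lemma \ref{kernel}, each of these finitely many conditions fails only for a set of $N_j$ of density zero.

Let $\eta\in\Gamma_K$ and $t\in\T^J$ be independent and uniformly distributed, and set
\[
u_K=\sum_{j,p}\frac{c_{j,p}\,e^{ip\cdot t}}{(ip_jN_j)^k}\,e_{\eta^*+p_jN_j\theta_j}.
\]
Write $\mathbf Nx=(N_s\,\theta_s\cdot x)_{s\leq J}\in\T^J$. Translation by $z$ replaces $t$ with $t+\mathbf Nz$ and multiplies $u_K$ by $e_\eta(z)$, which gives {\bf (i)}. We have $\hat u_K(0)=0$ and, uniformly,
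\[
D^ku_K(x)=e_\eta(x)\sum_jd_j(t+\mathbf Nx)\,\theta_j^k+O(1/K).
\]
Integrating first in $t$ gives {\bf (ii)}. Property {\bf (iii)} follows from \eqref{compact}, term by term.

By the choice of the $N_j$,
\[
Tu_K(y)=\sum_j\int e_\eta(x)\,d_j(t+\mathbf Nx)\,d\alpha_y^{\theta_j}(x)
\]
up to an error $O(1/K)$ in $L^1(\lambda)$. By \eqref{wiener} and dominated convergence, the nonatomic parts of the measures $\alpha^{\theta_j}_y$ are negligible after averaging in $\eta$. Hence
\begin{equation}\label{star}
\E\int_Y\Big|Tu_K(y)-\sum_xe_\eta(x)\sum_jd_j(t+\mathbf Nx)\,A^{\theta_j}(x,y)\Big|\,d\lambda\to0.
\end{equation}
The triangle inequality in the sum over $x$, followed by integration in $t$, gives the upper bound in {\bf (iv)}.

For the lower bound, multiply the sum over $x$ by $e_{-\eta}(\sigma(y))$ and average in $\eta$. This shows that its expected modulus is at least
\[
\norm{A(\sigma(y),y)}_F-\sum_{x\neq\sigma(y)}|\Delta_K(x-\sigma(y))|\,\norm{A(x,y)}_F.
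\]
The last sum tends to $0$ in $L^1(\lambda)$ by dominated convergence.
\end{proof}

For the test with the single step $(\theta,e^{it_1})$, \eqref{star} provides frequencies $\xi_K$ and integers $N_K\to\infty$ such that $\xi_K/N_K\to\theta$ and
\begin{equation}\label{single}
\int_Y\Big|\frac{Te_{\xi_K}(y)}{(iN_K)^k}-\sum_xe_{\xi_K}(x)A^\theta(x,y)\Big|\,d\lambda\to0.
\end{equation}

\begin{theorem}\label{linear}
For $\omega$-a.e.\ $(x,y)$ there is a linear map $V_{k,n}\to W$, again denoted by $A(x,y)$, such that $A^\theta(x,y)=A(x,y)\theta^k$ for all $\theta\in\Theta$.
\end{theorem}
\begin{proof}
Fix a Borel map $\sigma$ and a Borel set $H\subset Y$, and let $b(\theta)=\int_HA^\theta(\sigma(y),y)\,d\lambda$. By Proposition \ref{transfer} {\bf (ii)} and {\bf (iv)}, $\norm{b}_F\leq\norm T\|\theta^k\|_F$ for every test. By Lemma \ref{ornstein}, $b(\theta)$ is a linear function of $\theta^k$.

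Fix a basis $(\theta_s^k)_s$ of $V_{k,n}$ with $\theta_s\in\Theta$, and write $\theta^k=\sum_sw_s\theta_s^k$. Since $H$ is arbitrary, we get $A^\theta=\sum_sw_sA^{\theta_s}$ a.e.\ on the graph of $\sigma$. There are only countably many $\theta$ and countably many graphs to consider.
\end{proof}

\section{Isomorphic classification of $W^{k,1}$ and $BV^k$}

Let $E'$ be a space of type $(l,m)$ on $\Omega'\subset\R^m$, and let $U:W^{k,1}(\T^n)\to E'$ be bounded. Since the domain of $U$ is separable, there is a finite singular measure $\lambda^s$ on $\Omega'$ such that all the measures $\J Uu$ are absolutely continuous with respect to $\lambda=\Leb^m+\lambda^s$. We let $Tu$ be the density of $\J Uu$, and we let $A$ and $\omega$ be associated with $T$.

By Lemma \ref{cutoff}, \eqref{compact} and \eqref{inversion}, the components of the atoms that correspond to derivatives of order less than $l$ vanish. Thus Theorem \ref{linear} gives linear maps
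\[
A(x,y):V_{k,n}\to V_{l,m}.
\]

\begin{proposition}\label{injective}
Suppose that there is a bounded operator $P:E'\to BV^k(\T^n)$ with $PUu=u$ for all $u$. Then $A(x,y)$ is injective on a set of positive $\omega$-measure.
\end{proposition}
\begin{proof}
Let $f$ be a trigonometric polynomial and let $\chi\in\C+C_c^\infty(\Omega')$. We define
\[
Su=P\big(\chi\,U(fu)\big),\qquad\mu(\xi)=\widehat{Se_\xi}(\xi).
\]
The function $\mu$ is bounded. On trigonometric polynomials, $\int\tau_{-z}S\tau_z\,dz$ is the Fourier multiplier $\mu(D)$. Hence $\bar T=D^k\mu(D)$ satisfies
\begin{equation}\label{average}
\|\bar Tu\|_{L^1(\T^n)}\leq\norm P\int_{\T^n}\norm{\chi\,U(f\tau_zu)}_{E'}dz,
\end{equation}
and it extends to a bounded operator from $W^{k,1}(\T^n)$ to $L^1(\T^n;V_{k,n})$.

We apply \eqref{inversion} to $\bar T$ with $\sigma(y)=y$. For $\xi=\eta+N\theta$,
\[
(iN)^{-k}e_{-\xi}(y)\,\bar Te_\xi(y)=\mu(\xi)\,(\theta+\eta/N)^k.
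\]
So the atom of $\bar T$ at $(y,y)$ is $\Pi^\theta(f,\chi)\,\theta^k$, where
\[
\Pi^\theta(f,\chi)=\lim_{K\to\infty}\avg_\eta\ \lim_{L\to\infty}\avg_N\ \mu(\eta+N\theta).
\]
The form $\Pi^\theta$ is bilinear, and $\Pi^\theta(1,1)=1$.

Let $F$ be a test, and apply Proposition \ref{transfer} to the two operators $\bar T$ and $u\mapsto\chi T(fu)$. By \eqref{average} and {\bf (i)}, and then by Lemma \ref{cutoff} and {\bf (iii)},
\[
\E\|\bar Tu_K\|\leq\norm P\,\E\norm{\chi\,U(fu_K)}_{E'}\leq\norm P\,\E\norm{\chi\,T(fu_K)}+o(1).
\]
The two bounds in {\bf (iv)} now give
\begin{equation}\label{key}
\big\|\theta\mapsto\Pi^\theta(f,\chi)\,\theta^k\big\|_F\leq\norm P\int|f(x)|\,|\chi(y)|\,\norm{A(x,y)}_F\,d\omega.
\end{equation}

For a test with one step, \eqref{key} reads $|\Pi^\theta(f,\chi)|\,|\theta^k|\leq\norm P\int|f||\chi||A^\theta|\,d\omega$, and the measure $|A^\theta|\omega$ is finite. By bounded approximation, $\Pi^\theta$ extends to bounded Borel functions $f$ and $\chi$, and \eqref{key} remains valid. The resulting set function on Borel rectangles is finitely additive and is dominated by a multiple of $|A^\theta|\omega$. Hence there is $c^\theta\in L^1(\omega)$ such that
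\[
\Pi^\theta(f,\chi)=\int f(x)\chi(y)\,c^\theta(x,y)\,d\omega,\qquad\text{and in particular}\quad\int c^\theta\,d\omega=1.
\]
By \eqref{key}, the inequality
\[
\Big\|\theta\mapsto\theta^k\int_{\mathcal E}c^\theta\,d\omega\Big\|_F\leq\norm P\int_{\mathcal E}\norm{A}_F\,d\omega
\]
holds when $\mathcal E$ is a rectangle. By the triangle inequality and approximation, it holds for all Borel sets $\mathcal E$. The left side is a seminorm of finitely many integrals, and so is a countable supremum of real linear functions of them. It follows that
\[
\big\|\theta\mapsto c^\theta(x,y)\,\theta^k\big\|_F\leq\norm P\,\norm{A(x,y)}_F\qquad\text{for $\omega$-a.e. }(x,y).
\]
Using the countably many tests with rational coefficients, we may take the exceptional set independent of $F$.

At each remaining point, Lemma \ref{ornstein} gives a linear map $B$ such that
\[
B\,A(x,y)\,\theta^k=c^\theta(x,y)\,\theta^k\quad\text{for all }\theta\in\Theta.
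\]
By Lemma \ref{eigen}, $c^\theta(x,y)=c(x,y)$ does not depend on $\theta$, and $BA(x,y)=c(x,y)I$. Since $\int c\,d\omega=1$, the function $c$ is nonzero on a set of positive measure, and there $A(x,y)$ is injective.
\end{proof}

Proposition \ref{injective} already shows that $BV(\R^n)$ determines $n$. The next result is needed only to compare different orders. It is in the spirit of Tartar's localization principle for oscillations.

\begin{proposition}\label{cone}
For $\omega$-a.e.\ $(x,y)$ we have $A(x,y)\Lambda_{k,n}\subset\Lambda_{l,m}$.
\end{proposition}
\begin{proof}
We keep only the component of order $l$ of $T$. Fix $\theta\in\Theta$ and a Borel map $\sigma$, and let $a(y)=A^\theta(\sigma(y),y)$. Since $\Lambda_{l,m}$ is closed, it suffices to show that $a(y)\in\Lambda_{l,m}$ for $\lambda$-a.e.\ $y$.

We first consider $\lambda^s$. Alberti's theorem \cite{A} states that the singular part of the derivative of a vector-valued $BV$ function has a density of rank one with respect to its variation. We apply it to $D^{l-1}Uu$. A symmetric tensor of the form $M\otimes\zeta$ with $\zeta\in\R^m$ is a multiple of $\zeta^l$, so $Tu(y)\in\Lambda_{l,m}$ for $\lambda^s$-a.e.\ $y$. Taking trigonometric polynomials $u$ with rational coefficients, we see that for $\lambda^s$-a.e.\ $y$ the span of the vectors $Te_\xi(y)$ lies in $\Lambda_{l,m}$. By \eqref{inversion}, this span contains $a(y)$.

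We now consider $\Leb^m$. For a trigonometric polynomial $f$ with rational coefficients, let
\[
h_f(y)=\sum_{x\neq\sigma(y)}|f(x)|\,|A^\theta(x,y)|.
\]
Almost every $y_0$ is a Lebesgue point of all the functions $h_f$ and $f(\sigma)a$, and is a point where the finite measure $\sum_x|A^\theta(x,\cdot)|\,\lambda^s$ has density zero. Suppose that $a_0=a(y_0)\notin\Lambda_{l,m}$ at such a point.

Let $\pi$ be the orthogonal projection onto $a_0^\perp$. Then $\pi\zeta^l\neq0$ for $\zeta\in\R^m\setminus\{0\}$. So, for compactly supported $v$, $D^lv$ is obtained from $\pi D^lv$ by a smooth Fourier multiplier homogeneous of degree zero. The Calder\'on--Zygmund weak type estimate, applied to mollifications of $v$, gives
\begin{equation}\label{weak}
\Leb^m\big(\{|\nabla^lv|\geq|a_0|/2\}\big)\leq C\int|\pi D^lv|,
\end{equation}
where $\nabla^lv$ is the density of the absolutely continuous part of $D^lv$, and $C$ depends on $a_0$.

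Given $\epsilon>0$, choose $f$ close to $\Delta_K(\cdot-\sigma(y_0))$, with $K$ large, so that $|f(\sigma(y_0))-1|+h_f(y_0)<\epsilon$. For small $r$, let $0\leq\chi\leq1$ be a smooth function supported in $B(y_0,2r)$ and equal to $1$ on $B(y_0,r)$. Apply \eqref{single} to $u\mapsto\chi T(fu)$, and use Lemma \ref{cutoff} and \eqref{compact}. We find $\xi$ and $N$ such that $v=(iN)^{-k}\chi\,U(fe_\xi)$ satisfies
\[
\int\big|D^lv-\chi\,e_\xi(\sigma)\,a_0\,\Leb^m\big|\leq C\epsilon r^m,
\]
with $C$ independent of $\epsilon$ and $r$. The right side of \eqref{weak} is then at most $C\epsilon r^m$. For small $\epsilon$, the left side is at least half the volume of $B(y_0,r)$. This is a contradiction.
\end{proof}

We can now prove the main result of the paper.

\begin{theorem}\label{main}
Let $E$ be a space of type $(k,n)$ and let $E'$ be a space of type $(l,m)$. If $E$ is isomorphic to a complemented subspace of $E'$, then there is an injective linear map $V_{k,n}\to V_{l,m}$ that takes $\Lambda_{k,n}$ into $\Lambda_{l,m}$. Consequently,
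\[
n\leq m\qquad\text{and}\qquad\binom{n+k-1}{k}\leq\binom{m+l-1}{l}.
\]
If $E$ and $E'$ are isomorphic, then $n=m$, and $k=l$ unless $n=1$.
\end{theorem}
\begin{proof}
The linear map is provided by Lemma \ref{torus} and Propositions \ref{injective} and \ref{cone}. Its injectivity gives the second inequality. The set of complex lines contained in $\Lambda_{k,n}$ is homeomorphic to $\R P^{n-1}$. So the map induces a continuous injection of $\R P^{n-1}$ into $\R P^{m-1}$, and $n\leq m$ by invariance of domain.

If the two spaces are isomorphic, then both inequalities are equalities. Finally, $\binom{n+k-1}{k}$ is strictly increasing in $k$ when $n\geq2$.
\end{proof}

\begin{remark}
The exception $n=1$ is necessary, since $W^{k,1}(0,1)$ is isomorphic to $L^1(0,1)$ for every $k$. The word ``complemented'' cannot be omitted either, because every $W^{k,1}(\Omega)$ contains a copy of $L^1(0,1)$ and also embeds in it.
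\end{remark}

\section{Consequences for the dual of $BV$}

For $n\geq2$, let $CH_0(\R^n)$ be the space of distributions $\dv F$, where $F$ is a continuous field vanishing at infinity. It is a closed subspace of $BV_{\frac n{n-1}}(\R^n)^*$, and its dual is isomorphic to $BV_{\frac n{n-1}}(\R^n)$ \cite{DPT}. The space $\dot W^{1,1}(\R^n)^*$ consists of the divergences of bounded fields \cite[Lemma 4.1]{PT}.

\begin{theorem}\label{duals}
Let $n,m\geq2$. The following are equivalent:

{\bf (i)} $n=m$.

{\bf (ii)} $CH_0(\R^n)$ and $CH_0(\R^m)$ are isomorphic.

{\bf (iii)} There is a weak* continuous isomorphism of $BV_{\frac n{n-1}}(\R^n)^*$ onto $BV_{\frac m{m-1}}(\R^m)^*$.

{\bf (iv)} For some equivalent norms on $\dot W^{1,1}(\R^n)$ and $\dot W^{1,1}(\R^m)$, their duals are isometrically isomorphic.
\end{theorem}
\begin{proof}
Clearly {\bf (i)} implies the other statements. In {\bf (ii)} we pass to the adjoint, and in {\bf (iii)} to the operator between the preduals. In both cases $BV_{\frac n{n-1}}(\R^n)$ and $BV_{\frac m{m-1}}(\R^m)$ are isomorphic, so $n=m$ by Theorem \ref{main}.

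For {\bf (iv)} we use a theorem of Godefroy and Talagrand (see \cite[Section V]{G}): a Banach space that is isomorphic to a subspace of $L^1(0,1)$ is, up to isometry, the only predual of its dual. The gradient embeds $\dot W^{1,1}(\R^n)$ in $L^1$. So {\bf (iv)} implies that $\dot W^{1,1}(\R^n)$ and $\dot W^{1,1}(\R^m)$ are isomorphic, and Theorem \ref{main} applies again.
\end{proof}

\begin{remark}
We do not decide whether the duals in {\bf (iii)} or {\bf (iv)} can be isomorphic, for $n\neq m$, by a map that is neither weak* continuous nor isometric. In Proposition \ref{injective} the atoms are separated by smooth cutoff functions, and these do not suffice when the target is a bidual.
\end{remark}

\section{The spaces $C^k$ and Lipschitz-free spaces}

For uniform norms the atoms come directly from the Riesz representation theorem, and Lemma \ref{ornstein} is not needed. We use the following standard fact. Let $Z$ be a subspace of $C(\T^n;W)$, let $\lambda$ be a finite measure, and let $S:Z\to L^\infty(\lambda;W')$ be bounded, where $W$ and $W'$ are finite dimensional. Then there is a bounded measurable family of $\operatorname{Hom}(W,W')$-valued measures $\nu_y$ such that
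\begin{equation}\label{riesz}
Sg(y)=\int d\nu_y(z)\,g(z)\quad\text{a.e., for each }g\in Z.
\end{equation}
Indeed, $S$ extends to $C(\T^n;W)$ because $L^\infty$ is injective, and one applies the Riesz theorem at a.e.\ $y$ on a countable dense set.

Let $(\phi_j)$ be a sequence of standard mollifiers on $\T^m$.

\begin{proposition}\label{sup}
Let $E'$ be $C^l(\T^m)$ or $W^{l,\infty}(\T^m)$. Let $U:C^k(\T^n)\to E'$ and $P:E'\to W^{k,\infty}(\T^n)$ be bounded operators with $PUu=u$ for all $u$. Assume that $P(v*\phi_j)\to Pv$ in the sense of distributions for every $v\in E'$. Then $\dim V_{k,n}\leq\dim V_{l,m}$.
\end{proposition}
\begin{proof}
By \eqref{riesz} there is a bounded family of measures $\beta_x$ on $\T^m$ such that, for $v\in C^l(\T^m)$,
\[
D^kPv(x)=\int d\beta_x(y)\,D^lv(y)+\hat v(0)\,D^kP1(x)\quad\text{for a.e. }x.
\]
Write $d\beta_x(y)\,dx=B(x,y)\,d\pi(x,y)$, where $\pi$ is a finite positive measure and $B(x,y):V_{l,m}\to V_{k,n}$ is bounded. Let $\lambda$ be the marginal of $\pi$ in $y$.

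For $v\in E'$, let $\mathcal Dv$ be the weak* limit of $D^l(v*\phi_j)$ in $L^\infty(\lambda)$ along a fixed free ultrafilter. The operator $\mathcal D$ is linear and bounded. By the assumption on $P$, for all $v\in E'$ and all smooth $\rho$,
\begin{equation}\label{rep}
\int\rho\,D^kPv\,dx=\int\rho(x)B(x,y)\,\mathcal Dv(y)\,d\pi+\hat v(0)\int\rho\,D^kP1\,dx.
\end{equation}
For smooth $\chi$, the Leibniz rule gives $\mathcal D(\chi v)=\chi\mathcal Dv+Rv$, where $R:E'\to C(\T^m;V_{l,m})$ is compact. By \eqref{riesz} again, there is a bounded family of measures $\nu_y$ on $\T^n$ such that
\[
\mathcal DUe_\xi(y)=i^k\int e_\xi(z)\,d\nu_y(z)\,\xi^k\qquad\text{for }\xi\neq0.
\]

We apply \eqref{rep} to $v=\chi Ue_\xi$, with $\rho e_{-\xi}$ in place of $\rho$, and let $|\xi|\to\infty$. The function $w=Pv$ has norm $O(|\xi|^k)$ in $W^{k,\infty}$. Integrating by parts, we see that the left side is $i^k\,\widehat{\rho w}(\xi)\,\xi^k+O(|\xi|^{k-1})$.

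On the right side, the terms containing $R$ and $\hat v(0)$ are $|\xi|^k$ times the Fourier coefficients at $\xi$ of functions of $x$ that lie in a compact subset of $L^1(\T^n)$. So they are $o(|\xi|^k)$. The remaining term is $i^kM(\xi)\xi^k$, where
\[
M(\xi)=\int\rho(x)\chi(y)\,B(x,y)\int e_\xi(z-x)\,d\nu_y(z)\,d\pi(x,y).
\]
We conclude that
\begin{equation}\label{almost}
M(\xi)\,\xi^k=\widehat{\rho w}(\xi)\,\xi^k+o(|\xi|^k).
\end{equation}

Let $A(x,y)=\nu_y(\{x\}):V_{k,n}\to V_{l,m}$, and let
\[
M_0=\int\rho(x)\chi(y)\,B(x,y)A(x,y)\,d\pi.
\]
Since $\Delta_K\to0$ away from the origin, $\avg_\eta M(\eta+N\theta)\to M_0$ as $K\to\infty$, uniformly in $N$. In \eqref{almost} take $\xi=\eta+N\theta$, divide by $N^k$ and average in $\eta$. Letting first $N\to\infty$ and then $K\to\infty$, we get $M_0\theta^k\in\C\theta^k$ for every $\theta\in\Theta$. By Lemma \ref{eigen}, $M_0$ is a scalar. As $\rho$ and $\chi$ are arbitrary, $B(x,y)A(x,y)$ is a scalar for $\pi$-a.e.\ $(x,y)$.

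For $\rho=\chi=1$ we have $w=e_\xi$, and the same limit gives $M_0=I$. Hence $BA$ is a nonzero scalar at some point, and there $A$ is injective.
\end{proof}

\begin{theorem}\label{Ck}
Let $k,l\geq1$. If $C^k([0,1]^n)$ is isomorphic to a complemented subspace of $C^l([0,1]^m)$, then
\[
\binom{n+k-1}{k}\leq\binom{m+l-1}{l}.
\]
In particular, the spaces $C^k([0,1]^n)$ are pairwise non-isomorphic when $k$ is fixed and $n$ varies, and also when $n\geq2$ is fixed and $k$ varies.
\end{theorem}
\begin{proof}
As in Lemma \ref{torus}, the identity of $C^k(\T^n)$ factors through $C^k([0,1]^n)$. By means of a linear extension operator, the identity of $C^l([0,1]^m)$ factors through $C^l(\T^m)$. Since $v*\phi_j\to v$ in $C^l(\T^m)$, Proposition \ref{sup} applies.
\end{proof}

The Lipschitz-free space $\mathcal F(X)$ of a pointed metric space $X$ is the canonical predual of the space $\Lip_0(X)$ of Lipschitz functions that vanish at the base point. On bounded sets, the weak* topology of $\Lip_0(X)$ is that of pointwise convergence. The space $\mathcal F(\R^n)$ can be identified with the space of divergences of integrable fields.

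\begin{theorem}\label{free}
The space $\mathcal F(\R^n)$ is isomorphic to a complemented subspace of $\mathcal F(\R^m)$ if and only if $n\leq m$. In particular, the spaces $\mathcal F(\R^n)$ are pairwise non-isomorphic.
\end{theorem}
\begin{proof}
If $n\leq m$, then $\R^n$ is a Lipschitz retract of $\R^m$, and the retraction induces a projection.

For the converse we use Kaufmann's theorem \cite{Kf} that $\mathcal F(\R^m)$ is isomorphic to the Lipschitz-free space of a closed ball in $\R^m$. A small ball is a Lipschitz retract of $\T^m$, so $\mathcal F(\R^n)$ is isomorphic to a complemented subspace of $\mathcal F(\T^m)$. Taking adjoints, we find that the identity of $\Lip_0(\R^n)$ factors through $\Lip_0(\T^m)$ by weak* continuous operators.

Compose these with the two maps from the proof of Lemma \ref{torus}, choosing the base point of $\R^n$ outside the support of $\psi$, and with the projection $v\mapsto v-v(0)$ of $W^{1,\infty}(\T^m)$ onto $\Lip_0(\T^m)$. We obtain $U:C^1(\T^n)\to W^{1,\infty}(\T^m)$ and $P:W^{1,\infty}(\T^m)\to W^{1,\infty}(\T^n)$ with $PUu=u$. By weak* continuity, $P(v*\phi_j)\to Pv$ pointwise and boundedly. Proposition \ref{sup} with $k=l=1$ gives $n\leq m$.
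\end{proof}

\end{document}
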